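# Freiman's 3k−4 conjecture for left-orderable groups and for large sets in all torsion-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freiman conjectured that a finite subset $A$ of a torsion-free group with $|A^2|\le 3|A|-4$ lies in a short geometric progression. We prove this for all $A$ in left-orderable groups, and in every torsion-free group when $|A|$ exceeds an absolute constant. Both results follow from a sharp inequality for products of two sets. We deduce a conjecture of Böröczky, Pálfy and Serra, and lower the threshold in their main theorem from order $t^6$ to the optimal order $t^2$.

## 1. Introduction

Throughout, $A$ and $B$ are nonempty finite subsets of a torsion-free group $G$. Kemperman [14] proved

$$|AB|\ge |A|+|B|-1. \tag{K}$$

Freiman conjectured that his $3k-4$ theorem extends to $G$: if $|A^2|\le 3|A|-4$, then $A$ is covered by a progression of length at most $2|A|-3$ (see [3, Conjecture 1]).

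Call the pair $(A,B)$ **cyclic** if $A\subseteq xH$ and $B\subseteq Hy$ for some cyclic subgroup $H$ and some $x,y\in G$. The conjecture reduces to the case $A=B$ of the following inequality for noncyclic pairs:

$$|AB|\ge |A|+|B|+\min(|A|,|B|)-3. \tag{1}$$

Equality holds for $A=B=\{0,1\}\times\{1,\dots,m\}\subset\mathbb Z^2$.

### Previous results

- For abelian $G$, inequality (1) is due to Freiman when $A=B$ and to Ruzsa [17] in general.
- Freiman, Herzog, Longobardi and Maj [7] proved the conjecture for groups with a two-sided invariant order. For such groups, sets with $|A^2|\le3|A|-2$ are described in [8, 9].
- For one-sided orders, the conjecture was known under additional restrictions on the set or the group [15, 16].
- For general $G$, Brailovsky and Freiman [4] characterised equality in (K). Hamidoune, Lladó and Serra [13] proved $|AB|\ge|A|+|B|+1$ when $|B|\ge4$ and $A$ lies in no coset of a cyclic subgroup. Abdollahi and Jafari [1] obtained refinements, chiefly for unique product groups.
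- The strongest general result I know is due to Böröczky, Pálfy and Serra [3]. If $A$ lies in no coset of a cyclic subgroup and $|B|>32(t+3)^6$, then $|AB|>|A|+|B|+t$. For unique product groups their threshold is $4(2t+3)^3$. They showed that the threshold must be at least quadratic in $t$, and conjectured that a linear one suffices when $A=B$.

Thus the known range for Freiman's conjecture was $|A^2|\le2|A|+c|A|^{1/6}$ in general, and $|A^2|\le 2|A|+c|A|^{1/3}$ in left-orderable groups.

### New results

**Theorem 1.** There is an absolute constant $k_0$ such that a noncyclic pair $(A,B)$ in a torsion-free group $G$ satisfies (1) in each of the following cases:

1. $G$ is left-orderable (equivalently, right-orderable);
2. $\max(|A|,|B|)\ge k_0$.

**Corollary 2.** Suppose that $|A^2|\le3|A|-4$, and that $G$ is left-orderable or $|A|\ge k_0$. Then there are $x,g\in G$ with $x^{-1}gx=g^{\pm1}$ and

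$$A\subseteq\{x,xg,\dots,xg^{\ell}\},\qquad \ell=|A^2|-|A|\le 2|A|-4 .$$

The definition of a progression in [3] requires $x$ and $g$ to commute. This is automatic in Corollary 2 if $1\in A$. In general the minus sign must be allowed: in the Klein bottle group $\langle x,g\mid x^{-1}gx=g^{-1}\rangle$, the square of $\{x,xg,\dots,xg^{k-1}\}$ has $2k-1$ elements. This exception is already noted in [15].

**Corollary 3.** Let $t\ge1$ be an integer, and suppose that $A$ lies in no coset of a cyclic subgroup.

1. If $|A|\ge\max(k_0,t+4)$, then $|A^2|>2|A|+t$.
2. If $|B|\ge\max(k_0,64(t+4)^2)$, then $|AB|>|A|+|B|+t$.

Part 1 proves the Böröczky–Pálfy–Serra conjecture. Part 2 determines the order of their threshold.

We also obtain structure beyond $3k$. Call $(A,B)$ **2-covered** if, for some cyclic subgroup $H$, the set $A$ meets at most two left cosets of $H$ and $B$ meets at most two right cosets of $H$.

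**Theorem 4.** There is an absolute $\eta>0$ such that, if $|A|=|B|=k\ge1/\eta$ and $|AB|\le(3+\eta)k$, then $(A,B)$ is 2-covered.

The constants $k_0$ and $\eta$ come from compactness and the Breuillard–Green–Tao theorem, and the proof gives no values for them. I do not settle Freiman's conjecture for sets with $5\le|A|<k_0$ in groups that are not left-orderable.

### Method

The starting point is the induction used by Freiman, Herzog, Longobardi, Maj, Plagne, Robinson and Stanchescu [8, Proposition 1], which originates in [9]. In a bi-ordered group, deleting the largest element of a set destroys three products, unless the set generates a small abelian group.

We show that a one-sided order suffices if different elements may be deleted from the two factors (§3). For general $G$, we show that a large counterexample is covered by boundedly many progressions (§5). A weighted inequality in a quotient group (§4) reduces this to the 2-covered case (§6). The critical 2-covered configurations lift to a left-orderable amalgam, where the deletion argument applies.

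## 2. Two counting lemmas

The problem is invariant under $(A,B)\mapsto(xA,By)$ and $(A,B)\mapsto(B^{-1},A^{-1})$. "By symmetry" refers to the second operation. We use the standard fact that a torsion-free virtually cyclic group is cyclic.

**Lemma 5.** If $A\subseteq xH$ for a subgroup $H$, and $B$ meets at least two right cosets of $H$, then $|AB|\ge2|A|+|B|-2$. Consequently, a noncyclic pair satisfies (1) if either set lies in a coset of a cyclic subgroup.

*Proof.* Split $B$ into its part in one right coset and the remainder. The two products with $A$ are disjoint. Apply (K) to each. The second assertion follows, using symmetry. ∎

A **staircase of type $(r,s)$** consists of partitions $A=A_1\sqcup\dots\sqcup A_r$ and $B=B_1\sqcup\dots\sqcup B_s$ into nonempty sets such that

$$A_iB_j\cap A_{i'}B_{j'}=\emptyset\quad\text{whenever } i\le i',\ j\le j',\ (i,j)\ne(i',j').$$

Put $e_{ij}=|A_iB_j|-|A_i|-|B_j|+1\ge0$. Let $p_{ij}$ be the probability that a uniformly random increasing lattice path from $(1,1)$ to $(r,s)$ visits $(i,j)$. The next lemma is a form of a known planar inequality (see [11]).

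**Lemma 6.** Given a staircase of type $(r,s)$, we have

$$|AB|\ge(r+s-1)\Big(\frac{|A|}r+\frac{|B|}s-1\Big)+\sum_{i,j}p_{ij}e_{ij}.$$

*Proof.* The sets $A_iB_j$ along a path are disjoint. A path corresponds to a composition of $s-1$ into $r$ nonnegative parts, and these parts are exchangeable. So each index $i$ occurs $(r+s-1)/r$ times on average. Likewise each $j$ occurs $(r+s-1)/s$ times on average. Take expectations. ∎

With $k=\min(|A|,|B|)$, this gives

$$|AB|\ge|A|+|B|+\theta k-(r+s-1),\qquad \theta=\frac{s-1}r+\frac{r-1}s. \tag{2}$$

Call a staircase **short** if its type is $(1,2)$, $(2,1)$ or $(2,2)$. Then $\theta=1$, so a pair with a short staircase satisfies (1).

If $\max(r,s)\ge3$, then $\theta\ge7/6$. Indeed, $\theta\ge2$ if $\min(r,s)=1$, and otherwise $\theta\ge2-1/r-1/s\ge 7/6$.

## 3. Left-orderable groups

**Lemma 7 (deletion).** Let $(A,B)$ be a noncyclic pair in a left-orderable group. There are $a_*\in A$ and $b_*\in B$ with

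$$|AB|\ge|(A\setminus\{a_*\})(B\setminus\{b_*\})|+3.$$

*Proof.* Fix a left-invariant order, and let $a_0b_0=\max AB$. Replace $(A,B)$ by $(a_0^{-1}A,Bb_0^{-1})$. Replace the order by the left-invariant order in which $x$ precedes $y$ when $xb_0<yb_0$. We now have $1\in A\cap B$ and $\max AB=1$. In particular $A\cup B\subseteq AB$, and

$$ab<a\le1\qquad(a\in A,\ b\in B\setminus\{1\}). \tag{3}$$

By a *representation* we mean an expression $ab$ with $a\in A$ and $b\in B$. By (3), the only representation of $1$ is $1\cdot1$.

Let $g=\max(AB\setminus\{1\})$ and $H=\langle g\rangle$. By (3), every representation of $g$ has $a=1$ or $b=1$. In particular $g\in A\cup B$. All elements of $AB\cap H$ are nonnegative powers of $g$.

Since the pair is noncyclic, we can put $z=\max(AB\setminus H)$. If $z=ab$ with $b\ne1$, then $a>z$, so

$$a=g^i,\qquad b=g^{-i}z\qquad\text{for some } i\ge0. \tag{4}$$

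*Case 1: $gz<z$.* Then $g^{-i}z>z$ for $i\ge1$, so maximality of $z$ forces $i=0$ in (4). Every representation of $1$, $g$ or $z$ therefore has $a=1$ or $b=1$. Take $a_*=b_*=1$.

*Case 2: $gz>z$.* Since $z<1$, we have $z\le g^nz<g^n$ for all $n\ge0$. Let $p$ and $q$ be maximal with $g^p\in A$ and $g^q\in B$. Then $p+q\ge1$.

If $g^{p+q}=ab$, then $a\ge g^{p+q}>z$. Hence $a\in H$ and $b\in H$, which forces $a=g^p$.

In (4), the element $g^pb=g^{p-i}z$ belongs to $AB\setminus H$, so maximality of $z$ forces $i=p$.

Thus every representation of $1$, $g^{p+q}$ or $z$ has $a=g^p$ or $b=1$. Take $a_*=g^p$ and $b_*=1$. ∎

**Lemma 8.** Let $(A,B)$ be a noncyclic pair in a torsion-free group. Suppose that $A=A'\sqcup\{a\}$ and $B=B'\sqcup\{b\}$, where $(A',B')$ is a cyclic pair of nonempty sets. Then (1) holds.

*Proof.* Translate so that $A'$ and $B'$ contain $1$ and lie in a cyclic group $H$. By Lemma 5 we may assume $a,b\notin H$.

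The set $A'B'\subseteq H$ has at least $|A|+|B|-3$ elements. The sets $aB'$ and $A'b$ avoid $H$, and each has at least $\min(|A|,|B|)-1$ elements. Also $ab\notin aB'$. So if (1) fails, then

$$aB'=A'b\quad\text{and}\quad ab\in H.$$

Write $a=ub$ with $u\in A'$. Then $1\ne b^2\in H$ and $bB'b^{-1}=u^{-1}A'\subseteq H$.

For $v\in B'$, some power $v^m$ with $m\ge1$ lies in $\langle b^2\rangle$. Thus $(bvb^{-1})^m=v^m$ in $H$, and so $bvb^{-1}=v$. It follows that $B'=u^{-1}A'$, and in particular $u^{-1}\in B'$.

Hence $A\cup B$ lies in the abelian group $\langle B',b\rangle$. Squaring embeds this group in $H$, so it is cyclic, a contradiction. ∎

**Proof of Theorem 1, part 1.** Use induction on $\min(|A|,|B|)$. If this is at most $2$, apply (K). Otherwise delete the elements given by Lemma 7. If the remaining pair is cyclic, apply Lemma 8. If not, apply the induction hypothesis: the right side of (1) has dropped by exactly $3$, and the left side by at least $3$. ∎

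This has a consequence in all torsion-free groups.

**Lemma 9.** Every noncyclic 2-covered pair satisfies (1).

*Proof.* By Lemma 5 and translation, we may assume that $A$ meets exactly the two cosets $H,xH$, and $B$ meets exactly the two cosets $H,Hy$, where $H$ is cyclic. The four partial products lie in $H$, $xH$, $Hy$ and $xHy$. The only possible overlaps are $H\cap xHy$ and $xH\cap Hy$. If either is empty, a suitable numbering of the parts gives a staircase of type $(2,2)$, and we are done.

Otherwise choose $t_0\in xH\cap Hy$, and then $u\in H$ with $t_0ut_0\in H$. Put $t=t_0u$ and replace $B$ by $Bu$. Now

$$A\subseteq H\cup tH,\qquad B\subseteq H\cup Ht,\qquad t\notin H,\qquad 1\ne t^2\in H.$$

The subgroup $D=H\cap tHt^{-1}$ contains $t^2$ and is normalised by $t$. Hence $J=D\cup tD$ is a torsion-free virtually cyclic group, so it is infinite cyclic.

Form the amalgam $\widetilde G=H*_DJ$. An embedding $D\to\mathbb Q$ extends to a homomorphism $\widetilde G\to\mathbb Q$ that is injective on both factors. Its kernel acts freely on the Bass–Serre tree, so it is free. Free groups and subgroups of $\mathbb Q$ are left-orderable, and extensions preserve left-orderability. Thus $\widetilde G$ is left-orderable.

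We claim that the natural map $\widetilde G\to G$ is injective on $H\cup tH\cup Ht\cup tHt$. It is injective on each of the four sets. A coincidence in $G$ between two of them has the form $tv=wt$ or $tvt=w$, with $v,w\in H$. In both cases $tvt^{-1}\in H$, whence $v,w\in D$. The coincidence is then a relation in $J$, so it also holds in $\widetilde G$.

Therefore $(A,B)$ lifts to a pair in $\widetilde G$ with the same values of $|A|$, $|B|$ and $|AB|$. The lift is noncyclic because its image is. Apply part 1 of Theorem 1. ∎

## 4. A weighted inequality in arbitrary groups

In this section $Q$ is any group, possibly with torsion, and $F,E\subseteq Q$ are finite and nonempty. Call a set **thin** if it lies in a coset of a finite subgroup. Call the pair $(F,E)$ thin if $F\subseteq xK$ and $E\subseteq Ky$ for a single finite subgroup $K$.

We first recall Hamidoune's atom argument [12].

**Lemma 10.** If $F$ is not thin, there is a finite subgroup $K$ such that, for every finite nonempty $Y\subseteq Q$,

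$$|FY|-|Y|\ge|FK|-|K|\ge\tfrac12|FK|\ge\tfrac12|F|. \tag{5}$$

*Proof.* The function $Y\mapsto|FY|-|Y|$ is nonnegative, submodular and invariant under right translation. Let $K$ be a nonempty minimiser of least size, translated so that $1\in K$. For $y\in K$, the set $K\cap Ky^{-1}$ is nonempty, so it is a minimiser by submodularity. Hence $K=Ky^{-1}$, and $K$ is a subgroup. Since $F$ is not thin, $|FK|\ge2|K|$. ∎

If neither $F$ nor $E$ is thin, averaging (5) and its symmetric version gives

$$|FE|\ge\tfrac34(|F|+|E|),\qquad\text{so}\qquad \frac{|FE|}{|F|}+\frac{|FE|}{|E|}\ge3. \tag{6}$$

Now take weights $\lambda:F\to[0,\infty)$ and $\mu:E\to[0,\infty)$, with total masses $\alpha$ and $\beta$. Zero weights are allowed. Define

$$T=\sum_{z\in FE}\max\{\lambda(x)+\mu(y):x\in F,\ y\in E,\ xy=z\}.$$

Passing to subsets of $F$ and $E$ does not increase $T$. Subtracting a constant $c$ from either weight function decreases $T$ by $c|FE|$.

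**Proposition 11.**

1. If the pair $(F,E)$ is not thin, then $T\ge\alpha+\beta+\min(\alpha,\beta)$.
2. If $\alpha,\beta>0$ and $T\le\alpha+\beta+\min(\alpha,\beta)$, then there is a finite subgroup $K$ such that $F$ meets at most two left cosets of $K$ and $E$ meets at most two right cosets of $K$.

*Proof.* We always have $T\ge\alpha+\beta$. Indeed, suppose by symmetry that $|F|\ge|E|$, and let $y_0$ maximise $\mu$. The products $xy_0$ contribute at least $\alpha+|F|\mu(y_0)\ge\alpha+\beta$.

Applying this to each coset separately gives, for a subgroup $K$:

$$\text{if } F\subseteq xK \text{ and } E \text{ meets } r \text{ right cosets of } K, \text{ then } T\ge r\alpha+\beta. \tag{7}$$

The symmetric statement also holds.

*Part 1.* Use induction on $|F|+|E|$. If $F$ or $E$ is thin, apply (7) or its symmetric version, with $r\ge2$. Otherwise put

$$\tau=\min\big(|F|\min\lambda,\ |E|\min\mu\big).$$

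Subtract $\tau/|F|$ from $\lambda$ and $\tau/|E|$ from $\mu$. By (6), $T$ decreases by at least $3\tau$. The desired lower bound decreases by exactly $3\tau$. Some point now has weight zero, and we delete it. Its set remains nonempty and the other set is still not thin, so the induction hypothesis applies.

*Part 2.* Let $F_+$ and $E_+$ be the sets of points of positive weight. If $F$ or $E$ is thin, (7) gives the conclusion. If the pair $(F_+,E_+)$ is thin, apply (7) to $(F_+,E)$ and its symmetric version to $(F,E_+)$, with the same $K$. We may therefore assume that none of $F$, $E$ and $(F_+,E_+)$ is thin.

Take a small $\tau>0$. Restrict $E$ to $E_+$ and subtract $\tau/|E_+|$ from $\mu$. Then restrict $F$ to $F_+$ and subtract $\tau/|F_+|$ from $\lambda$. By part 1, the remaining value of $T$ is at least $\alpha+\beta+\min(\alpha,\beta)-3\tau$. Hence

$$\frac{|FE_+|}{|E_+|}+\frac{|F_+E_+|}{|F_+|}\le3. \tag{8}$$

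Suppose $F_+\subseteq xK$ with $K$ finite. Then $E_+$ meets at least two right cosets of $K$, so the second term in (8) is at least $2$. Thus $|FE_+|=|E_+|$. This puts $F^{-1}F$ in the left stabiliser of $E_+$, which is finite. So $F$ is thin, a contradiction. Hence $F_+$ is not thin, and by symmetry neither is $E_+$.

Comparing (8) with (6) for $(F_+,E_+)$ now gives $|F_+|=|E_+|=:q$ and $|FE_+|=3q/2$. Let $K$ be the subgroup given by Lemma 10 for $F$. For $Y=E_+$ we have $|FY|-|Y|=q/2\le|F|/2$, so equality holds throughout (5). Thus

$$F=F_+=FK,\qquad q=2|K|.$$

By symmetry $E=E_+$. Applying (5) with $Y=KE$ gives

$$3q/2=|FE|=|F(KE)|\ge|KE|+q/2.$$

Therefore $|KE|\le2|K|$, as required. ∎

## 5. Covering by boundedly many progressions

We use three published results. In each, the implied constants depend only on $C$. A $C$-approximate group is a finite symmetric set $S\ni1$ such that $S^2$ is covered by $C$ left translates of $S$.

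- **Breuillard–Green–Tao** [5, Corollary 1.7], in the torsion-free case. If $|AB|\le C\sqrt{|A||B|}$, then $A$ is covered by $O(1)$ cosets of a nilpotent subgroup with $O(1)$ generators and class $O(1)$.
- **Tao** [18, Theorem 4.6]. Under the same hypothesis, $A$ is covered by $O(1)$ left translates of an $O(1)$-approximate group of size $O(|A|)$.
- **Freiman's theorem** (see [2, Theorem 1.2]). A sufficiently large finite set $W\subset\mathbb Z^d$ with $|W+W|\le C|W|$ lies in a progression $\{w+\sum_{i=1}^m t_iv_i:0\le t_i<L_i\}$ with $m=O(1)$ and $\prod L_i=O(|W|)$. The progression can be taken 2-proper: the sum of two of its elements determines the sum of their coordinate vectors.

**Conventions for §§5–6.** We consider a sequence $(G_n,A_n,B_n)$ with each $G_n$ torsion-free, fix a nonprincipal ultrafilter $\omega$, and suppress the index $n$. All assertions are meant for $\omega$-almost all $n$, and all limits are along $\omega$. Thus a bounded integer is constant, and a nonnegative quantity is either $o(k)$ or $\gg k$. We assume

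$$k=\min(|A|,|B|)\to\infty,\qquad |A|,|B|=O(k).$$

**Proposition 12.** Suppose that, for a fixed $\varepsilon>0$,

$$\sqrt{|AB|}\le(1-\varepsilon)\big(\sqrt{|A|}+\sqrt{|B|}\big). \tag{9}$$

Then $A\subseteq XP$ and $B\subseteq PY$, where $|X|,|Y|=O(1)$ and $P=\{h^t:|t|\le M\}$ for some $h\ne1$ and $M=O(k)$.

*Proof.* We use Ruzsa's covering argument in the following form.

**(C)** If $|A\cap xS|\gg k$, then $B\subseteq S^{-1}SY$ with $|Y|=O(1)$. Symmetrically, if $|B\cap Sy|\gg k$, then $A\subseteq XSS^{-1}$ with $|X|=O(1)$.

To prove (C), take $Y\subseteq B$ maximal such that the sets $(A\cap xS)y$, for $y\in Y$, are disjoint.

By two applications of (C), it suffices to find $\gg k$ elements of $A$ in a set $\{xh^t:0\le t<L\}$ with $L=O(k)$.

*Step 1: a minimal nilpotent subgroup.* Call a subgroup *large* if one of its left cosets contains $\gg k$ elements of $A$. A right coset is a left coset of a conjugate, so Breuillard–Green–Tao provides a large finitely generated nilpotent subgroup of bounded Hirsch length.

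Choose such a subgroup $N$ with the least possible Hirsch length $d$. Then $d\ge1$. Every large subgroup of $N$ has Hirsch length $d$, and hence finite index in $N$.

By (C), we can write $A=\bigsqcup x_iA_i$ and $B=\bigsqcup B_jy_j$ with boundedly many nonempty $A_i,B_j\subseteq N$, using distinct cosets $x_iN$ and distinct cosets $Ny_j$. Let $A_1$ and $B_1$ be the largest pieces, and put $\rho=\sqrt{|B_1|/|A_1|}$.

Suppose that all pairs $(A_i,B_1)$ and $(A_1,B_j)$ violate (9). Summing over $i$, and separately over $j$, gives

$$\sqrt{|AB|}>(1-\varepsilon)(1+\rho)\sqrt{|A|},\qquad \sqrt{|AB|}>(1-\varepsilon)(1+\rho^{-1})\sqrt{|B|}.$$

Since $(1+\rho)^{-1}+(1+\rho^{-1})^{-1}=1$, this contradicts (9).

So one of these pairs, say $(U,V)$, satisfies (9). One of $U,V$ has size $\gg k$. Since $|UV|\ge\max(|U|,|V|)$, inequality (9) shows that both do. A left translate of $U$ is contained in $A$.

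*Step 2: projections.* Let $\pi:U\cup V\to\mathbb Z$ be a map such that $uv$ determines $\pi(u)+\pi(v)$ for $u\in U$, $v\in V$. We claim that

$$|\pi(U)|=O(1)\quad\text{or}\quad|\pi(U)|\gg k. \tag{10}$$

The fibres of $\pi$ form a staircase of type $(r,s)$ with $r=|\pi(U)|$. If $r\to\infty$ and $r=o(k)$, then Lemma 6 and Cauchy–Schwarz give

$$|UV|\ge(1-o(1))(r+s)\Big(\frac{|U|}r+\frac{|V|}s\Big)\ge(1-o(1))\big(\sqrt{|U|}+\sqrt{|V|}\big)^2.$$

This contradicts (9) for $(U,V)$.

*Step 3: $N$ is abelian.* Take a surjective homomorphism $\pi:N\to\mathbb Z$. Its kernel has infinite index, so it is not large. Thus $|\pi(U)|\to\infty$, and (10) gives $|\pi(U)|\gg k$.

By Tao's theorem in $N$, the set $U$ is covered by $O(1)$ left translates of an $O(1)$-approximate group $S\subseteq N$ of size $O(k)$. Then $|\pi(S)|\gg k$, and

$$|\pi(S)|\cdot|S^4\cap\ker\pi|\le|S^5|=O(k).$$

So $|S^4\cap\ker\pi|=O(1)$.

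Take any $t\in S$. The commutators $sts^{-1}t^{-1}$ with $s\in S$ take $O(1)$ values. Therefore $S$, and hence $U$, is covered by $O(1)$ left cosets of the centraliser $C_N(t)$. This centraliser is large, so it has finite index in $N$.

Roots are unique in a torsion-free nilpotent group, so an element whose centraliser has finite index is central. As $t$ was arbitrary, $S\subseteq Z(N)$. Then $Z(N)$ is large and has finite index, and the same fact shows that $N$ is abelian.

*Step 4: one long direction.* Write $N\cong\mathbb Z^d$ additively. By Plünnecke's inequality, $W=U\cup V$ satisfies $|W+W|=O(k)$. Apply Freiman's theorem, and let $L_1$ be the longest side. Then $L_1\to\infty$.

Let $\pi$ be the first coordinate in the progression. We have

$$L_1\ge|\pi(U)|\ge\frac{|U|}{L_2\cdots L_m}\gg L_1.$$

By 2-properness, (10) applies and gives $L_1\gg k$. So $U$ is covered by $L_2\cdots L_m=O(1)$ progressions of difference $v_1$ and length $L_1=O(k)$. One of them contains $\gg k$ elements of $U$, as required. ∎

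## 6. From boundedly many progressions to two cosets

**Proposition 13.** Under the conventions of §5, suppose that

$$|AB|\le|A|+|B|+k+o(k). \tag{11}$$

Then $(A,B)$ is 2-covered or has a short staircase.

*Proof.* Since $(\sqrt{|A|}+\sqrt{|B|})^2\ge|A|+|B|+2k$, Proposition 12 applies. After translating, write

$$A=\bigsqcup_i x_iA_i,\qquad B=\bigsqcup_jB_jy_j,\qquad x_1=y_1=1,$$

with boundedly many nonempty $A_i,B_j\subseteq P=\{h^t:|t|\le M\}$.

The sequences $h,x_i,y_j$ define elements of the ultraproduct $\mathbf G=\prod_\omega G_n$, and $h$ has infinite order there. Consider the subgroup

$$\Gamma=\{\gamma\in\mathbf G:\ \gamma^{-1}h^p\gamma=h^q\text{ for some }p,q\in\mathbb Z\setminus\{0\}\}.$$

Here $p$ and $q$ are independent of $n$. The formula $\Delta(\gamma)=|q/p|$ defines a homomorphism $\Gamma\to\mathbb Q_{>0}$. Every sequence of powers $(h_n^{t_n})$ commutes with $h$, so it represents an element of $\ker\Delta$.

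*Claim.* If $x_iA_iB_jy_j$ and $x_{i'}A_{i'}B_{j'}y_{j'}$ have $\gg k$ common elements, then $x_i^{-1}x_{i'}\in\Gamma$ and $y_jy_{j'}^{-1}\in\Gamma$.

Indeed, the equation $x_ih^sy_j=x_{i'}h^ty_{j'}$ in $G_n$ then has $\gg k$ solutions with $|s|,|t|\le2M$. The difference $(p,q)$ of two solutions satisfies

$$x_ih^px_i^{-1}=x_{i'}h^qx_{i'}^{-1},\qquad y_j^{-1}h^py_j=y_{j'}^{-1}h^qy_{j'}.$$

These equations define a subgroup of $\mathbb Z^2$ that meets both axes trivially, so it is cyclic. It has $\gg k$ points in a box of side $O(k)$. Its generator is therefore bounded, hence constant, and has both coordinates nonzero. This proves the claim.

*Step 1: pieces outside $\Gamma$.* Let $A'$ be the union of the pieces with $x_i\in\Gamma$, and put $A''=A\setminus A'$. Define $B'$ and $B''$ similarly. Both $A'$ and $B'$ are nonempty.

Suppose that $A''$ and $B''$ are both nonempty. By the claim, the four sets $A'B'$, $A'B''$, $A''B'$, $A''B''$ have pairwise intersections of size $o(k)$. Then (K) gives $|AB|\ge2|A|+2|B|-o(k)$, contradicting (11).

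Suppose that $A''$ is empty and $B''$ is not. Then $AB'\cap AB''=\emptyset$, since a sequence of common elements would represent an element both inside and outside $\Gamma$. This gives a short staircase. The opposite case is symmetric. We may therefore assume that all $x_i,y_j$ lie in $\Gamma$.

*Step 2: pieces outside $\ker\Delta$.* Group the pieces of $A$ by the value of $\Delta(x_i)$, and those of $B$ by the value of $\Delta(y_j)$, in increasing order. Since $\Delta$ is a homomorphism, this is a staircase of some bounded type $(r,s)$. By (2) and (11), we have $r,s\le2$.

Either this staircase is short, or $r=s=1$. So we may assume that $\Delta(x_i)=\Delta(y_j)=1$ for all $i,j$.

*Step 3: the quotient.* Taking a common multiple of the exponents, we find a constant $p\ge1$ such that all $x_i,y_j$ normalise $D=\langle h^p\rangle$ in $G_n$. Let $Q$ be the quotient by $D$ of the subgroup generated by $h$ and all the $x_i,y_j$.

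The images $F=\{\xi_1,\dots,\xi_m\}$ and $E=\{\zeta_1,\dots,\zeta_l\}$ of $A$ and $B$ in $Q$ have bounded size. So $m$, $l$ and the list of coincidences $\xi_i\zeta_j=\xi_{i'}\zeta_{j'}$ are independent of $n$. Regarding elements of $Q$ as cosets of $D$, define

$$\lambda(\xi_i)=\lim_\omega\frac{|A\cap\xi_i|}k,\qquad \mu(\zeta_j)=\lim_\omega\frac{|B\cap\zeta_j|}k.$$

The total masses satisfy $\min(\alpha,\beta)=1$. By (K),

$$|AB\cap\xi_i\zeta_j|\ge|A\cap\xi_i|+|B\cap\zeta_j|-1.$$

This also holds for points of limiting weight zero, since their fibres are nonempty. Hence

$$T\le\lim_\omega|AB|/k\le\alpha+\beta+1.$$

For almost every $n$, part 2 of Proposition 11 gives a finite subgroup $K\le Q$ such that $F$ meets at most two left cosets of $K$ and $E$ meets at most two right cosets. The preimage of $K$ is torsion-free and virtually cyclic, so it is cyclic. Thus $(A,B)$ is 2-covered. ∎

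## 7. Proofs of the main results

Two more lemmas handle sets of very different sizes.

**Lemma 14.** Suppose that a noncyclic pair $(A,B)$ violates (1), and that $k=|B|\le|A|$. Then some noncyclic pair $(U,B)$ with $k\le|U|\le10k$ violates (1).

*Proof.* By (K), $k\ge3$. Following [12], choose a finite set $U$ with $|U|\ge k$ that minimises $|UB|-|U|$, and subject to this has least size $u$. Then $|UB|-u\le2k-4$, so $(U,B)$ violates (1). By Lemma 5, $B$ lies in no coset of a cyclic subgroup, so $(U,B)$ is noncyclic.

For $g\ne1$ we have $gU\ne U$, since $G$ is torsion-free. If $|U\cap gU|\ge k$, submodularity would make $U\cap gU$ a smaller minimiser. Hence $|U\cap gU|\le k-1$ for $g\ne 1$. Since $\sum_g|U\cap gU|=u^2$, it follows that

$$\sum_g|U\cap gU|^2\le ku^2.$$

The equations $u_1u_2^{-1}=u_3u_4^{-1}$ and $u_3^{-1}u_1=u_4^{-1}u_2$ are equivalent, so this sum equals $\sum_g|U\cap Ug|^2$.

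For $g\in BB^{-1}$ we have $|U\cap Ug|\ge2u-|UB|\ge u-2k$. Also $|BB^{-1}|\ge2k-1$ by (K). If $u>10k$, we obtain $(2k-1)(4/5)^2\le k$, which is false for $k\ge3$. ∎

**Lemma 15.** If $B$ lies in no coset of a cyclic subgroup, then $|AB|-|A|\ge\frac14\sqrt{|A|}$.

*Proof.* We use the averaging argument of Coulhon and Saloff-Coste [6]. The set $S=BB^{-1}$ generates an infinite group that is not virtually cyclic. By Wilkie and van den Dries [19], in such a group $|S^m|-|S^{m-1}|\ge m+1$ for every $m\ge1$. So $|S^m|>2|A|$ for $m=\lfloor2\sqrt{|A|}\rfloor$.

Since $\sum_g|A\cap Ag|=|A|^2$, some $g\in S^m$ has $|Ag\setminus A|\ge|A|/2$. On the other hand, $|As\setminus A|\le|AB|-|A|$ for $s\in S$, and the function $g\mapsto|Ag\setminus A|$ is subadditive. Thus $m(|AB|-|A|)\ge|A|/2$. ∎

**Proof of Theorem 1, part 2.** Suppose there are noncyclic pairs violating (1) with $k=\min(|A|,|B|)\to\infty$. By Lemma 14 and symmetry, we may assume $|A|,|B|\le10k$. By Proposition 13, almost all these pairs are 2-covered or have a short staircase. They then satisfy (1), by Lemma 9 or by (2). This is a contradiction.

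So there is an absolute constant $k_1$ such that (1) holds for noncyclic pairs with $\min(|A|,|B|)\ge k_1$. Put $k_0=64k_1^2$. By symmetry, it remains to treat $|B|<k_1$ and $|A|\ge k_0$. If $B$ lies in a coset of a cyclic subgroup, apply Lemma 5. Otherwise Lemma 15 gives $|AB|\ge|A|+2k_1>|A|+2|B|$. ∎

**Proof of Corollary 2.** By Theorem 1, the pair $(A,A)$ is cyclic. Fix $a\in A$ and put

$$H=\langle a^{-1}A\rangle,\qquad H'=\langle Aa^{-1}\rangle=aHa^{-1}.$$

Both groups are infinite cyclic. Since $A\subseteq aH$, Lemma 5 forces $A\subseteq Ha$, so $H'\subseteq H$. By symmetry $H=H'$. Thus $a$ normalises $H$.

We now use the $3k-4$ theorem for two summands, due to Freiman, Lev–Smeliansky and Stanchescu (see [10, Chapter 7]). It states that if $X,Y\subset\mathbb Z$ have $k$ elements each and $|X+Y|\le3k-4$, then each lies in an arithmetic progression with $|X+Y|-k+1$ terms.

Apply it to $a^{-1}A$ and $Aa^{-1}$ in $H$, whose product has $|A^2|$ elements. Since $a^{-1}A$ contains $1$ and generates $H$, the ratio $g$ of its progression generates $H$. Hence $A\subseteq ag^j\{1,g,\dots,g^\ell\}$ for some $j$. The element $x=ag^j$ normalises $H$, so $x^{-1}gx=g^{\pm1}$. ∎

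**Proof of Corollary 3.** Part 1 follows directly from Theorem 1, as does part 2 when $|A|\ge t+4$. If $|A|<t+4$, the symmetric form of Lemma 15 gives $|AB|-|B|\ge2(t+4)>|A|+t$. ∎

**Proof of Theorem 4.** Suppose the theorem is false. Then there is a sequence of pairs that are not 2-covered, with $|A|=|B|=k\to\infty$ and $|AB|\le3k+o(k)$. By Proposition 13, almost all of them have a short staircase.

For a short staircase, every $p_{ij}$ is at least $1/2$, and the main term in Lemma 6 is at least $3k-3$. So $e_{ij}=o(k)$ for all $i,j$.

Let $A_i$ and $B_j$ be the largest parts. Each has at least $k/2$ elements, so by Theorem 1 they form a cyclic pair, with subgroup $H$ say. If another part $B_{j'}$ met two right cosets of $H$, Lemma 5 would give $e_{ij'}\ge|A_i|-1\ge k/2-1$, which is impossible. So each part of $B$ lies in one right coset of $H$. By symmetry, each part of $A$ lies in one left coset. Hence $(A,B)$ is 2-covered, a contradiction. ∎

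## References

1. A. Abdollahi, F. Jafari, *Cardinality of product sets in torsion-free groups and applications in group algebras*, arXiv:1808.08708.
2. Y. Bilu, *Structure of sets with small sumset*, Astérisque 258 (1999).
3. K. J. Böröczky, P. P. Pálfy, O. Serra, *On the cardinality of sumsets in torsion-free groups*, Bull. London Math. Soc. 44 (2012); arXiv:1009.6140.
4. L. V. Brailovsky, G. A. Freiman, *On a product of finite subsets in a torsion-free group*, J. Algebra 130 (1990).
5. E. Breuillard, B. Green, T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012); arXiv:1110.5008.
6. T. Coulhon, L. Saloff-Coste, *Isopérimétrie pour les groupes et les variétés*, Rev. Mat. Iberoamericana 9 (1993).
7. G. A. Freiman, M. Herzog, P. Longobardi, M. Maj, *Small doubling in ordered groups*, J. Aust. Math. Soc. 96 (2014).
8. G. A. Freiman, M. Herzog, P. Longobardi, M. Maj, A. Plagne, D. J. S. Robinson, Y. V. Stanchescu, *On the structure of subsets of an orderable group with some small doubling properties*, arXiv:1505.00419.
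9. G. A. Freiman, M. Herzog, P. Longobardi, M. Maj, A. Plagne, Y. V. Stanchescu, *Small doubling in ordered groups: generators and structure*, arXiv:1501.01838.
10. D. J. Grynkiewicz, *Structural Additive Theory*, Springer, 2013.
11. D. J. Grynkiewicz, O. Serra, *Properties of two-dimensional sets with small sumset*, J. Combin. Theory Ser. A 117 (2010).
12. Y. O. Hamidoune, *An isoperimetric method in additive theory*, J. Algebra 179 (1996).
13. Y. O. Hamidoune, A. S. Lladó, O. Serra, *On subsets with small product in torsion-free groups*, Combinatorica 18 (1998).
14. J. H. B. Kemperman, *On complexes in a semigroup*, Indag. Math. 18 (1956).
15. Mohan, Neetu, B. R. Shankar, *On small doubling in right-ordered groups and Baumslag–Solitar groups*, Results Math. 80 (2025), article 122.
16. Mohan, Neetu, *On small doubling in right-ordered groups and Baumslag–Solitar groups II*, arXiv:2607.11194.
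17. I. Z. Ruzsa, *Sum of sets in several dimensions*, Combinatorica 14 (1994).
18. T. Tao, *Product set estimates for non-commutative groups*, Combinatorica 28 (2008).
19. A. J. Wilkie, L. van den Dries, *An effective bound for groups of linear growth*, Arch. Math. 42 (1984).
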